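\documentclass[leqno]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Mthm}[thm]{Main Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Locally minimizing closed geodesics]
{Flat tori in hyper-K\"ahler manifolds,\\
the spectrum of the Jacobi operator,\\
and locally minimizing closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that compact simply connected Ricci-flat manifolds can carry closed geodesics which locally minimize length. Such geodesics were predicted by Gao and Douglas, and by a theorem of Bourguignon they do not exist on $K3$ surfaces. Rotating the complex structure, we compute exactly the Jacobi spectrum of certain closed geodesics on the variety of lines of a cubic fourfold, and we find local minima among them. We also decide for which Ricci-flat special holonomy groups a loop in a compact simply connected manifold can be forced to grow before it contracts. This happens for $SU(n)$ with $n\geq3$, $G_2$ and $Spin(7)$, and never for $Sp(n)$.
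\end{abstract}

\maketitle

\section{\bf Introduction}

Let $(X,g)$ be a compact Riemannian manifold. Let $\Lambda X$ be the Hilbert manifold of loops $c\colon\R/\Z\to X$ of class $H^1$, with the energy $\En(c)=\frac12\int|\dot c|^2$. A non-constant closed geodesic is {\it locally minimizing} if it is a local minimum of $\En$. Equivalently, no loop uniformly close to it is shorter.

We call a non-empty compact set $\cT\subset\Lambda X$ a {\it trap} if $\En$ takes a constant value $e>0$ on $\cT$ and $\En>e$ on the rest of a neighborhood of $\cT$. The members of a trap are locally minimizing closed geodesics, and none of them can be contracted without raising its energy. If $\pi_1(X)\neq1$, the shortest non-contractible closed geodesics form a trap. We are interested in the case where $X$ is simply connected and Ricci-flat.

Let $C_1,C_2\subset\PP^2$ be smooth cubic curves with equations $f_1,f_2$. Let $X(f_1,f_2)$ be the variety of lines on the smooth cubic fourfold
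$$
f_1(z_0,z_1,z_2)+f_2(z_3,z_4,z_5)=0 .
$$
By \cite{Ya}, it has a unique Ricci-flat K\"ahler metric whose K\"ahler class is the first Chern class of the Pl\"ucker line bundle. We always use this metric. By \cite{BD} and \cite{Be}, $X(f_1,f_2)$ is simply connected and has holonomy $Sp(2)$. We prove:

\begin{Mthm}
$(1)$ If $C_1\cong\C/(\Z+\tau\Z)$ with ${\rm Im}\,\tau>3/\pi$, then $X(f_1,f_2)$ has a locally minimizing closed geodesic of length $\sqrt{3/{\rm Im}\,\tau}$.
\newline
$(2)$ No compact simply connected hyper-K\"ahler manifold has a trap.
\newline
$(3)$ Each of the groups $SU(n)$ $(n\geq3)$, $G_2$ and $Spin(7)$ is the holonomy group of a compact simply connected Riemannian manifold which has a trap.
\end{Mthm}

For instance, (1) applies to $f_1=z_1^2z_2-z_0^3+z_0z_2^2$, where $\tau=\sqrt{-1}$, because $3<\pi$. By (1), the word ``trap'' in (2) cannot be replaced by ``locally minimizing closed geodesic''. Parts (2) and (3) together cover all the special holonomy groups of irreducible simply connected Ricci-flat manifolds. From (2) we obtain an analogue of Klingenberg's theorem on positively curved manifolds of even dimension.

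\begin{cor}
In a compact simply connected hyper-K\"ahler manifold, every loop of length $\ell$ can be contracted to a point through loops of length at most $\ell$. The injectivity radius is equal to the conjugate radius.
\end{cor}

The problem goes back to Bourguignon and Yau \cite{BY}, who showed that the curvature of a hyper-K\"ahler $4$-manifold vanishes along any closed geodesic of index zero. Bourguignon \cite[Th.\,2.9]{Bou} then proved that a hyper-K\"ahler $4$-manifold with a locally minimizing closed geodesic is flat. This gives (2) in dimension four. Later, Gao and Douglas \cite{GD} argued from string theory that compact Calabi--Yau manifolds should have locally minimizing closed geodesics. Their conjecture was studied by Lye \cite{Ly} on Kummer surfaces, and by Oliveira \cite{Ol}, who located closed geodesics of positive index on collapsing $K3$ surfaces. To our knowledge, no locally minimizing closed geodesic was known on any compact simply connected Ricci-flat manifold, and it was not known what remains of Bourguignon's theorem in higher dimensions. The Main Theorem 1.1 answers these two questions. It does not decide the conjecture for a prescribed manifold with holonomy $SU(n)$, such as the quintic threefold, and we do not treat the counting law proposed in \cite{GD}.

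Our proof of (1) resembles the method of Yoshikawa \cite{Yo}, who used a trick of Donaldson to evaluate a spectral invariant of a real $K3$ surface. A Riemannian invariant of a hyper-K\"ahler metric may be computed in any of its complex structures, and a good choice turns it into a holomorphic quantity. Here the invariant is the spectrum of the Jacobi operator. The manifold $X(f_1,f_2)$ contains an abelian surface which is holomorphic in all the complex structures. To each geodesic in it we attach a rotated complex structure, in which the curvature term of the Jacobi operator is read off from a Chern class. This gives the whole spectrum, although the metric is not explicit.

For (2), we move a geodesic of a trap by all the complex structures, and it sweeps out a flat four-dimensional leaf. A Chern--Simons argument and Liouville's theorem then produce a Killing field, which is impossible. For (3), we follow the suggestion of \cite{GD} to look near orbifold limits, and we use the convergence theorems of Tosatti and Joyce.

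The paper has the following plan. Sect.\,2 expresses the Jacobi operator through the hyper-K\"ahler structure. In Sect.\,3 we compute its spectrum and prove (1). Sect.\,4 contains the proofs of (2) and Corollary 1.2, and Sect.\,5 the proof of (3).

\section{\bf Hyper-K\"ahler structures and closed geodesics}

\subsection{The Jacobi endomorphism}
A {\it hyper-K\"ahler structure} on $(X,g)$ consists of parallel orthogonal complex structures $I_1,I_2,I_3$ with $I_1I_2=I_3$. We set $I_0=1$. For a unit vector $(c_a)\in\R^3$, the sum $\sum c_aI_a$ is again a parallel complex structure. The metric is Ricci-flat, hence real analytic \cite{DK}. The curvature $R(x,y)=[\nabla_x,\nabla_y]-\nabla_{[x,y]}$ satisfies
\begin{equation}\label{sym}
R(x,y)I_a=I_aR(x,y),\qquad R(I_ax,I_ay)=R(x,y).
\end{equation}
In particular, for a cyclic permutation $(a,b,c)$ of $(1,2,3)$,
\begin{equation}\label{asd}
R(I_bv,I_cv)=-R(v,I_av).
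\end{equation}
For $v\in TX$, define symmetric endomorphisms
$$
K_vx:=R(x,v)v,\qquad K_v^a:=I_a^{-1}K_vI_a\quad(0\leq a\leq3).
$$
The next lemma is a form of the Bianchi identity.

\begin{lem}\label{jac}
One has $I_aR(v,I_av)=K_v+K_v^a$ for $a=1,2,3$. Moreover,
$$
\sum_{a=0}^3K^a_v=0,\qquad
K_v=\frac12\sum_{a=1}^3I_aR(v,I_av),\qquad
\sum_{a=1}^3\langle K_vI_av,I_av\rangle=0 .
$$
\end{lem}

\begin{proof}
Let $I=I_a$. By \eqref{sym}, the identity
$$
R(v,Iv)Ix+R(Iv,Ix)v+R(Ix,v)Iv=0
$$
reads $IR(v,Iv)x-K_vx+IK_vIx=0$. This is the first assertion. It shows that $K_v+K_v^1$ anticommutes with $I_2$, that is, $K^2_v+K^3_v=-(K_v+K^1_v)$. Summing the first assertion over $a$ now gives the formula for $K_v$. The last identity follows from $\sum_{a=0}^3\langle K_v^av,v\rangle=0$ and $K_vv=0$.
\end{proof}

\subsection{The loop space}
We refer to \cite{Kl} for the basic properties of $\Lambda X$. For a vector field $V$ along a smooth loop $c$, set
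$$
Q_c(V):=\int_0^1\left(|\nabla_tV|^2-\langle K_{\dot c}V,V\rangle\right)dt .
$$
If $c_s$ is a variation of $c$ with velocity $V$ and acceleration $A=\nabla_s\partial_sc_s|_{s=0}$, then
\begin{equation}\label{second}
\frac{d^2}{ds^2}\Big|_{s=0}\En(c_s)=Q_c(V)+d\En_c(A).
\end{equation}
At a closed geodesic $\gamma$, the Hessian $Q_\gamma$ is the quadratic form of the {\it Jacobi operator} $-\nabla_t^2-K_{\dot\gamma}$.

\begin{lem}\label{sub}
Let $X$ be a compact real analytic Riemannian manifold without traps. For every $e>0$, each path component of $\Lambda^e:=\{\En\leq e\}$ contains a constant loop.
\end{lem}

\begin{proof}
For large $m$, the space $\Lambda^e$ deformation retracts, without increase of energy, onto the set $P^e\subset X^m$ of closed geodesic $m$-gons of energy at most $e$. This set is compact and semianalytic, hence locally path connected. So every path component $\Lambda'$ of $\Lambda^e$ is open and closed in $\Lambda^e$, and $\En$ attains its minimum on $\Lambda'$. The minimizers are local minima of $\En$ on $\Lambda X$. Hence they are closed geodesics and form a compact subset of $P^e$. If the minimum were positive, this subset would be a trap.
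\end{proof}

\section{\bf A flat torus in a variety of lines}

In this section $X=X(f_1,f_2)$, with complex structure $I_1$. The K\"ahler forms of $I_2$ and $I_3$ are the real and imaginary parts of a holomorphic symplectic form $\eta$, which spans $H^{2,0}(X)$.

\subsection{An automorphism of order three}
Write $\C^6=V_1\oplus V_2$, so that $C_i\subset\PP(V_i)$. Let $\zeta=e^{2\pi\sqrt{-1}/3}$. The linear map which is $1$ on $V_1$ and $\zeta$ on $V_2$ induces an automorphism $\rho$ of $X$. The lines joining a point of $C_1$ to a point of $C_2$ lie on the cubic, and they form a surface
$$
T\cong C_1\times C_2\subset X
$$
fixed pointwise by $\rho$. This automorphism and its fixed surface appear in \cite{Na} and \cite{Kaw}. Let $S_i$ be the pull-back to $T$ of $\mathcal O_{C_i}(-1)$, and let $h_i=c_1(S_i^*)$. The K\"ahler class of $X$ restricts to $h_1+h_2$.

\begin{lem}\label{split}
There is a decomposition $TX|_T=TT\oplus L\oplus L'$, where $L$ and $L'$ are line bundles on which $d\rho$ acts by $\zeta$ and $\zeta^{-1}$, and $c_1(L)=h_1-h_2$.
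\end{lem}

\begin{proof}
Along $T$, the tangent bundle of the Grassmannian is $\bigoplus_{i,j}\Hom(S_i,V_j/S_j)$. At the line spanned by $x_1\in V_1$ and $x_2\in V_2$, a vector $(\phi_{ij})$ is tangent to $X$ if and only if
$$
s^2\,(df_1)_{x_1}(s\phi_{11}x_1+t\phi_{21}x_2)
+t^2\,(df_2)_{x_2}(s\phi_{12}x_1+t\phi_{22}x_2)=0
$$
for all $s,t\in\C$. This means that each $\phi_{ij}$ takes values in the line bundle $S_j':=\ker(df_j)/S_j$. We have $\Hom(S_j,S_j')=TC_j$, which is trivial, so that $S'_j\cong S_j$. Take $L=\Hom(S_1,S_2')$ and $L'=\Hom(S_2,S_1')$.
\end{proof}

\subsection{The curvature along the torus}
Let $\alpha_i$ be the translation invariant form on $T$ representing $h_i$, and set $\varphi:=\alpha_1-\alpha_2$. Let $N=L\oplus L'$, regarded as a real bundle of rank $4$. The first two parts of the following proposition are instances of general facts on trianalytic submanifolds (cf.\ \cite{Ve}).

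\begin{prop}\label{curv}
$(1)$ $T$ is totally geodesic and flat, with K\"ahler form $\alpha_1+\alpha_2$.
\newline
$(2)$ The normal bundle $N$ has a parallel orthogonal complex structure $J$ commuting with $I_1,I_2,I_3$, such that
$$
R(x,y)|_N=-2\pi\,\varphi(x,y)\,J,\qquad x,y\in TT.
$$
The holonomy of $N$ along any loop in $T$ has the form $e^{\theta J}$.
\newline
$(3)$ For a unit vector $v\in TT$, the sum $I_v:=\sum_{a=1}^3\varphi(v,I_av)I_a$ is a complex structure, and
$$
K_v|_{TT}=0,\qquad K_v|_N=-\pi\,I_vJ .
$$
\end{prop}

\begin{proof}
By the uniqueness of the Ricci-flat metric, $\rho$ is an isometry. Write $\rho^*\eta=\lambda\eta$. Then $\lambda^3=1$. Since $\eta^2$ is a holomorphic volume form and $\det d\rho=1$ along $T$, we also have $\lambda^2=1$. So $\lambda=1$, and $d\rho$ commutes with all the $I_a$.

By Lemma \ref{split}, $T$ is a component of the fixed locus of $\rho$. Hence it is totally geodesic and holomorphic for all the $I_a$. The induced metric is therefore hyper-K\"ahler. In particular it is the Ricci-flat metric in the class $h_1+h_2$, which is the flat one. This proves (1).

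The endomorphism $d\rho$ of $TX|_T$ is parallel and orthogonal, so the decomposition of Lemma \ref{split} is parallel and orthogonal. Set $J=(d\rho-d\rho^{-1})/\sqrt3$ on $N$. It equals $I_1$ on $L$ and $-I_1$ on $L'$, and it commutes with the $I_a$. Hence $I_2L=L'$. The curvature of $L$ is $-2\pi\varphi'J$, where $\varphi'$ is a closed real $2$-form representing $c_1(L)$. By \eqref{sym}, $\varphi'$ has type $(1,1)$ for all three complex structures. Hence it is anti-self-dual, and so harmonic. This forces $\varphi'=\varphi$. Thus the assertions of (2) hold on $L$. They hold on $L'=I_2L$ as well, because curvature, holonomy and $J$ commute with $I_2$.

The vectors $v,I_1v,I_2v,I_3v$ form an orthonormal basis of the tangent space of $T$, and $|\varphi(v,\cdot)|=1$. Therefore $\sum_a\varphi(v,I_av)^2=1$. The formulas for $K_v$ follow from (1), (2) and Lemma \ref{jac}.
\end{proof}

\subsection{The spectrum of the Jacobi operator}

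\begin{thm}\label{spec}
Let $\gamma$ be a closed geodesic of $T$ of length $\ell$, parametrized by arc length, with normal holonomy $e^{\theta J}$, $|\theta|\leq\pi$.
\newline
$(1)$ The eigenvalues of the Jacobi operator of $\gamma$ in $X$ are
$$
\Big(\frac{2\pi k}{\ell}\Big)^2,\qquad
\Big(\frac{\theta+2\pi k}{\ell}\Big)^2+\pi,\qquad
\Big(\frac{\theta+2\pi k}{\ell}\Big)^2-\pi\qquad(k\in\Z),
$$
where each $k$ contributes with real multiplicities $4,2,2$, respectively.
\newline
$(2)$ $\gamma$ is locally minimizing in $X$ if $|\theta|>\sqrt\pi\,\ell$, and it is not if $|\theta|<\sqrt\pi\,\ell$.
\newline
$(3)$ If $\ell^2<\pi$, then a translate of $\gamma$ in $T$ is locally minimizing in $X$.
\end{thm}

\begin{proof}
Since $\varphi$ is parallel, $I_{\dot\gamma}$ is one fixed complex structure $I$ of $X$. The endomorphism $IJ$ of $\gamma^*N$ is a parallel symmetric involution commuting with $J$. It anticommutes with any complex structure $\sum c_aI_a$ that anticommutes with $I$. So its two eigenbundles are $J$-complex line bundles, and both have holonomy $e^{\theta J}$. By Proposition \ref{curv} (3), the Jacobi operator is $-\nabla_t^2\pm\pi$ on them, and it is $-\nabla_t^2$ on the trivial flat bundle $\gamma^*TT$. Fourier expansion gives (1).

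If $|\theta|<\sqrt\pi\,\ell$, there is a negative eigenvalue. If $|\theta|>\sqrt\pi\,\ell$, the Hessian is non-negative, and its kernel consists of the parallel fields tangent to $T$. This kernel is the tangent space of the critical manifold formed by the translates of $\gamma$. By the Morse--Bott lemma, $\gamma$ is a local minimum. This proves (2).

By Stokes' theorem, translating $\gamma$ by a vector $w$ changes $\theta$ by $\pm2\pi\ell\,\varphi(\dot\gamma,w)$ modulo $2\pi$. As $\varphi$ is non-degenerate, some translate has $\theta=\pi$. Now (3) follows from (2).
\end{proof}

\begin{proof}[Proof of the Main Theorem 1.1 $(1)$]
The flat curve $C_1\times\{{\rm pt}\}$ has area $3$. Its closed geodesics in the class $1\in\Z+\tau\Z$ satisfy $\ell^2=3/{\rm Im}\,\tau<\pi$, so Theorem \ref{spec} (3) applies.
\end{proof}

\begin{rem}
Another translate of $\gamma$ has $\theta=0$ and can be shortened. So these local minima do not belong to a trap. Products with $K3$ surfaces give locally minimizing closed geodesics on compact simply connected hyper-K\"ahler manifolds of every dimension $4n\geq8$.
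\end{rem}

\section{\bf Traps in hyper-K\"ahler manifolds}

In this section $X$ is an arbitrary compact hyper-K\"ahler manifold.

\subsection{Deforming a locally minimizing geodesic}
For $0\leq a\leq3$, let $H_a$ be the vector field on the total space $TX$ whose value at $v$ is the horizontal lift of $I_av$. Let $\Phi^a_s$ be its flow. Thus $\Phi^0_s$ is the geodesic flow. We use the variations $I_a\dot\gamma$ of \cite{BY}, together with the maximum principle.

\begin{prop}\label{move}
Let $\gamma\in\Lambda X$ be a locally minimizing closed geodesic, $v=\dot\gamma(0)$, and $a\in\{1,2,3\}$. For small $|s|$, the geodesic with initial velocity $\Phi_s^av$ is closed with period $1$. Moreover, $R(v,I_av)v=0$.
\end{prop}

\begin{proof}
{\it Step 1.} We work in the chart $\xi\mapsto\exp_\gamma\xi$ of $\Lambda X$. Let $\cN$ be the kernel of the Jacobi operator, $p$ the $L^2$-orthogonal projection onto $\cN$, and $\cN^\perp=\ker p$. The second derivative $D^2\En$ is positive definite on $\cN^\perp$ at $\xi=0$, and hence near $\xi=0$. By the implicit function theorem, there are a ball $B\subset\cN$ around $0$ and a smooth map $w\colon B\to\cN^\perp$ with $w(0)=0$, such that $d\En$ vanishes on $\cN^\perp$ at the loop $c_x:=\exp_\gamma(x+w(x))$. By the regularity theory of ordinary differential equations, $c_x(t)$ is smooth in $(x,t)$. Set $f(x)=\En(c_x)$. We may assume that $f\geq f(0)$ on $B$.

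At $c_x$ we have $d\En(V)=df_x(pV)$. Therefore, after shrinking $B$,
\begin{equation}\label{grad}
|d\En(V)|\leq C|df_x|\,\|V\|_{L^2},\qquad
\|\nabla_t\dot c_x\|_{L^2}\leq C|df_x| .
\end{equation}
Differentiating the equation for $w$, we see that $y+dw_x(y)$ is $D^2\En$-orthogonal to $\cN^\perp$ for all $y\in\cN$. Hence
\begin{equation}\label{block}
D^2\En(V,V)=D^2f(pV,pV)+D^2\En(V',V'),
\end{equation}
where $V':=V-pV-dw_x(pV)\in\cN^\perp$.

Let $V_a(x)$ be the expression of $I_a\dot c_x$ in the chart, and set $Y_a=pV_a$. The $Y_a$ are smooth vector fields on $B$. By Lemma \ref{jac},
$$
\sum_{a=1}^3Q_{c_x}(I_a\dot c_x)=3\|\nabla_t\dot c_x\|_{L^2}^2.
$$
With \eqref{second}, \eqref{grad} and \eqref{block}, this yields
\begin{equation}\label{super}
\sum_{a=1}^3D^2f(Y_a,Y_a)\leq\sum_{a=1}^3D^2\En(V_a,V_a)\leq C'|df| .
\end{equation}

{\it Step 2.} We claim that $Z=\{f=f(0)\}$ is invariant under the local flow of $Y_a$. By Bony's theorem \cite[Th.\,2.1]{Bon}, it suffices to show that $\langle Y_a(x_0),x_0-z\rangle=0$ whenever a closed ball $B'\subset B$ with center $z$ and radius $r$ meets $Z$ only at a boundary point $x_0$.

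Suppose this fails. By \eqref{super}, there is a bounded vector field $b$ such that the operator $Pu=\sum_aD^2u(Y_a,Y_a)-du(b)$ satisfies $Pf\leq0$. For large $\lambda$, Hopf's barrier $\psi=e^{-\lambda|x-z|^2}-e^{-\lambda r^2}$ satisfies $P\psi>0$ on a small ball $U$ around $x_0$. For small $\epsilon>0$, the function $u=f-f(0)-\epsilon\psi$ is positive on $\partial U$, because $f>f(0)$ on $\partial U\cap B'$ and $\psi<0$ outside $B'$. Since $u(x_0)=0$, it has an interior minimum. There $Pu\geq0$, whereas $Pu<0$ on $U$. This proves the claim.

{\it Step 3.} On $Z$ we have $df=0$ and $D^2f\geq0$. So $c_x$ is a closed geodesic for $x\in Z$, and \eqref{block} and \eqref{super} give $V_a'=0$ there. Let $x(s)$ be the integral curve of $Y_a$ through $0$, and $c(s,t)=c_{x(s)}(t)$. The equation $V_a'=0$ says that $\partial_sc=I_a\dot c$. Therefore
$$
\nabla_t\dot c=0,\qquad \nabla_s\dot c=\nabla_t\partial_sc=I_a\nabla_t\dot c=0 .
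$$
It follows that $\dot c(s,0)=\Phi^a_sv$ and that $R(\dot c,I_a\dot c)\dot c=0$.
\end{proof}

\subsection{Flat leaves}
In this subsection we assume that $X$ has a trap $\cT$. We identify each geodesic of $\cT$ with its initial velocity, so that $\cT$ becomes a compact set of non-zero vectors in $TX$.

\begin{lem}\label{action}
The flows $\Phi^0,\dots,\Phi^3$ preserve $\cT$ and commute on $\cT$.
\end{lem}

\begin{proof}
For $v\in\cT$, the set of $s$ with $\Phi^a_sv\in\cT$ is closed. It is open by Proposition \ref{move} (or by reparametrization, if $a=0$), because the flows preserve $|v|$ and a loop near $\cT$ with the same energy lies in $\cT$. So $\cT$ is invariant.

Up to sign, $[H_a,H_b]$ at $v$ is the vertical lift of $R(I_av,I_bv)v$. It vanishes on $\cT$ by Proposition \ref{move} and \eqref{asd}. Hence $d\Phi^a_s(H_b)=H_b$ at the points of $\cT$, and $\Phi_s^a$ maps the integral curves of $H_b$ in $\cT$ to integral curves of $H_b$.
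\end{proof}

We get an action $\Phi_x$, $x=(x_0,\dots,x_3)\in\R^4$, on $\cT$. For $v\in\cT$, let $u(x)\in X$ be the base point of $\Phi_xv$. We call $u\colon\R^4\to X$ the {\it leaf} of $v$. It has period $1$ in $x_0$, and the fields $\partial_au=I_a\Phi_xv$ are parallel along $u$. Thus $u$ is a totally geodesic homothetic immersion, and its tangent spaces are invariant under the $I_a$. The curvature $F_{ab}=R(\partial_au,\partial_bu)$ of $u^*TX$ is bounded, and by \eqref{asd},
\begin{equation}\label{inst}
F_{23}=-F_{01},\qquad F_{31}=-F_{02},\qquad F_{12}=-F_{03}.
\end{equation}
Let $h(v)$ be the holonomy of $TX$ around the closed geodesic $v\in\cT$, and set $m(v)=\dim\ker(h(v)-1)$.

\begin{lem}\label{mult}
The function $m$ is constant on each orbit of $\R^4$.
\end{lem}

\begin{proof}
Let $\gamma\in\cT$, and let $(\cdot,\cdot)$ be the $L^2$-product of vector fields along $\gamma$. Since $Q_\gamma(I_bV)\geq0$, we have $(K^b_{\dot\gamma}V,V)\leq\|\nabla_tV\|^2$ for $0\leq b\leq3$. By Lemma \ref{jac},
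$$
I_aF_{0a}=K^0_{\dot\gamma}+K^a_{\dot\gamma}=-K^b_{\dot\gamma}-K^c_{\dot\gamma},
\qquad\{a,b,c\}=\{1,2,3\}.
$$
So this symmetric operator satisfies $|(I_aF_{0a}V,V)|\leq2\|\nabla_tV\|^2$. Polarizing, and using that $I_a$ is parallel and orthogonal, we get $|(F_{0a}V,W)|\leq2\|\nabla_tV\|\,\|\nabla_tW\|$. Since $F_{0a}$ is skew-symmetric, it follows that
\begin{equation}\label{bound}
|(F_{0a}V,V)|\leq2\|\nabla_tV\|^2
\end{equation}
for complex vector fields $V$ and the Hermitian product.

Consider the self-adjoint operators $D_s=\sqrt{-1}\,\nabla_t$ along the geodesics $\Phi^a_sv$. Their kernels have dimension $m(\Phi^a_sv)$. After parallel transport in $s$, they form an analytic family with compact resolvents, and $\partial_sD_s=-\sqrt{-1}F_{0a}$. By Rellich's theorem \cite[Chap.\,VII]{Kat}, their eigenvalues and unit eigenvectors can be arranged in analytic branches. By \eqref{bound}, each branch satisfies $|\lambda'(s)|\leq2\lambda(s)^2$. Hence a branch that vanishes for one $s$ vanishes identically.
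\end{proof}

\begin{prop}\label{flat}
There is a leaf on which $F=0$.
\end{prop}

\begin{proof}
Let $\cT'\subset\cT$ be the set where $m$ is maximal. It is compact by semicontinuity, and invariant by Lemma \ref{mult}. Since $m$ is constant on the compact set $\cT'$, there is $\epsilon>0$ such that no $h(v)$ with $v\in\cT'$ has an eigenvalue $e^{\sqrt{-1}\theta}$ with $0<\theta<2\epsilon$.

Let $u$ be the leaf of some $v\in\cT'$, and let $W$ be the restriction of $u^*TX\otimes\C$ to $\{0\}\times\R^3$. Parallel transport in $x_0$ turns the connection on $\{t\}\times\R^3$ into a connection $\nabla^t$ on $W$, with curvature $F^t$. We have $\partial_t\nabla^t=\sum_aF_{0a}dx_a$. By \eqref{inst},
$$
\Omega:=\int_0^1\tr(\partial_t\nabla^t\wedge F^t)\,dt
=\Big(\int_0^1\sum_{a=1}^3|F_{0a}|^2dt\Big)\,dx_1\wedge dx_2\wedge dx_3 .
$$
We show that $\Omega$ has a bounded primitive on $\R^3$.

The holonomy $h$ is an automorphism of $W$, and $\nabla^1=h^{-1}\circ\nabla^0\circ h$. In particular $\nabla^0h$ is bounded. Let $\Theta=\log h$, with the branch cut along the ray through $e^{\sqrt{-1}\epsilon}$. By the Cauchy integral formula, $\Theta$ and $\nabla^0\Theta$ are bounded. The path $\widetilde\nabla^t=e^{-t\Theta}\circ\nabla^0\circ e^{t\Theta}$ also joins $\nabla^0$ to $\nabla^1$. Its velocity $\widetilde\nabla^t\Theta$ is bounded, and by the Bianchi identity,
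$$
\tr(\partial_t\widetilde\nabla^t\wedge\widetilde F^t)=d\tr(\Theta\widetilde F^t)=d\tr(\Theta F^0).
$$
For the family $\nabla=r\nabla^t+(1-r)\widetilde\nabla^t$, with curvature $F_\nabla$, one has the transgression formula
$$
\partial_r\tr(\partial_t\nabla\wedge F_\nabla)-\partial_t\tr(\partial_r\nabla\wedge F_\nabla)
=d\tr(\partial_r\nabla\wedge\partial_t\nabla).
$$
Since $\partial_r\nabla=0$ for $t=0,1$, integration over $[0,1]^2$ gives $\Omega=d\beta$ with
$$
\beta=\tr(\Theta F^0)+\int_0^1\!\!\int_0^1\tr(\partial_r\nabla\wedge\partial_t\nabla)\,dr\,dt ,
$$
and $\beta$ is bounded.

By Stokes' theorem, the integral of $\Omega$ over the ball $B_k\subset\R^3$ of radius $k$ is $O(k^2)$. Push the normalized Lebesgue measure of $[0,1]\times B_k$ forward to $\cT'$ by $x\mapsto\Phi_xv$, and take a weak limit along a sequence $k\to\infty$. We obtain an $\R^4$-invariant probability measure on $\cT'$, for which the continuous function $w\mapsto\sum_a|R(w,I_aw)|^2$ has integral zero. This function vanishes on the support of the measure, which is invariant. The leaf of any point of the support has $F=0$.
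\end{proof}

\subsection{A Killing field}
We recall the spinor description of the curvature (cf.\ \cite{Sa}). One has $TX\otimes\C=E\otimes\C^2$, where $E$ is a bundle with a connection and a parallel symplectic form $\omega$, and $\C^2$ is the trivial bundle with its symplectic form $\varepsilon$. The metric is $\omega\otimes\varepsilon$, and the $I_a$ act on $\C^2$ and generate its endomorphism algebra. The curvature acts on $E$ only, and
$$
\omega\big(R(e_1\otimes p,e_2\otimes q)e_3,e_4\big)=\varepsilon(p,q)\,\Psi(e_1,e_2,e_3,e_4)
$$
for a totally symmetric tensor $\Psi$. By the second Bianchi identity, $(\nabla_{e_0\otimes p}\Psi)(e_1,\dots,e_4)$ is symmetric in $e_0,\dots,e_4$.

Set $\Psi_k=\nabla^k\Psi$. It has $k+4$ arguments in $E$ and $k$ arguments in $\C^2$. By a {\it term of type $\Psi_i*\Psi_j$} we mean the product of $\Psi_i$ and $\Psi_j$ with one $\omega$-contraction between the two factors, the given $E$-arguments being distributed among their remaining $E$-slots. The $\C^2$-arguments are constant vectors and play no role below.

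\begin{lem}\label{perm}
A permutation of the $E$-arguments changes $\Psi_k$ by a linear combination, with constant coefficients, of terms of type $\Psi_i*\Psi_j$ with $i+j=k-2$.
\end{lem}

\begin{proof}
By the Ricci identity and the Leibniz rule, exchanging two adjacent derivatives produces only such terms. So we may move any derivative to the innermost position, exchange its $E$-argument with an argument of $\Psi$ by the Bianchi identity, and move it back. These transpositions and the symmetries of $\Psi$ generate all permutations.
\end{proof}

\begin{prop}\label{par}
If $F=0$ on a leaf $u$, then $\nabla^kR$ is parallel along $u$ for every $k\geq0$.
\end{prop}

\begin{proof}
The complexified tangent space of the leaf is invariant under the $I_a$. So it is $P\otimes\C^2$ for a parallel subbundle $P\subset u^*E$ of rank $2$, on which $\omega$ is non-degenerate. The condition $F=0$ says that $u^*E$ is flat and that
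\begin{equation}\label{two}
\Psi(e,e',\cdot,\cdot)=0,\qquad e,e'\in P.
\end{equation}
In a parallel frame of $u^*E$, each $\Psi_k$ is a bounded vector-valued function on $\R^4$. We must show that it is constant.

Let $\Delta$ be the Euclidean Laplacian. Since $u$ is totally geodesic, $\Delta\Psi_k$ is a constant multiple of the trace of $\Psi_{k+2}$ over $P\otimes\C^2$ in the two outermost derivatives. As $\omega|_P$ is skew, this trace antisymmetrizes two $E$-arguments, both taken from $P$. By Lemma \ref{perm}, we get:
\begin{itemize}
\item[$(*)$] $\Delta\Psi_k$ is a linear combination, with constant coefficients, of terms of type $\Psi_i*\Psi_j$ with $i+j=k$. Their $E$-arguments are those of $\Psi_k$ and two additional constant vectors of $P$.
\end{itemize}

Let $e\in P$ be constant. Each term of $\Delta\Psi(e,\cdot,\cdot,\cdot)$ has three arguments in $P$. Two of them fall into the same factor, so the term vanishes by \eqref{two}. By Liouville's theorem, $\Psi(e,\cdot,\cdot,\cdot)$ is constant. In each term of $\Delta\Psi$, the two additional vectors lie either in the same factor, and the term vanishes, or in different factors, and the term is constant. A bounded function on $\R^4$ with constant Laplacian is constant. Hence $\Psi_0=\Psi$ is constant.

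Now let $k\geq1$, and assume that $\Psi_0,\dots,\Psi_{k-1}$ are constant. Consider a component of $\Psi_k$ with an argument in $P$. By Lemma \ref{perm}, moving this argument into the outermost derivative changes the component by a constant. The result is a derivative of $\Psi_{k-1}$ along the leaf, which is zero. So all such components are constant.

In $(*)$, the terms with $i,j<k$ are constant. A term of type $\Psi_0*\Psi_k$ vanishes by \eqref{two} if both additional vectors lie in $\Psi_0$. Otherwise $\Psi_k$ has an argument in $P$, and the term is constant. Thus $\Delta\Psi_k$ is constant, and so is $\Psi_k$.
\end{proof}

\begin{proof}[Proof of the Main Theorem 1.1 $(2)$]
Suppose that $X$ is simply connected and has a trap. By Propositions \ref{flat} and \ref{par}, there is a vector $v\neq0$ with $\nabla_v(\nabla^kR)=0$ for all $k\geq0$. By Nomizu's theorem \cite{No}, on a simply connected real analytic Riemannian manifold such a vector is the value of a global Killing field. By Bochner's theorem, a Killing field on a compact Ricci-flat manifold is parallel. Its dual $1$-form is then closed and nowhere zero. This is impossible on a compact simply connected manifold.
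\end{proof}

\begin{proof}[Proof of Corollary 1.2]
A loop of length $\ell$ and constant speed has energy $\ell^2/2$, and all loops in $\Lambda^{\ell^2/2}$ have length at most $\ell$. So the first assertion follows from Lemma \ref{sub}.

Let $r$ be the conjugate radius. We use two lemmas of Klingenberg (see \cite{AM}). The long homotopy lemma says that a non-constant closed geodesic cannot be contracted through loops of length less than $2r$. By the first assertion, every non-constant closed geodesic therefore has length at least $2r$. The other lemma says that the injectivity radius is the minimum of $r$ and half the length of a shortest non-constant closed geodesic. Hence it equals $r$.
\end{proof}

\section{\bf Traps for the other special holonomy groups}

\subsection{Traps near an orbifold}
Let a finite abelian group $\Gamma$ act isometrically on a compact Riemannian manifold $(M,g_0)$. Let $\sigma\in\Gamma$ have no fixed points. The function $\delta(x)=d(x,\sigma x)$ is $\Gamma$-invariant and has a minimum $\delta_0>0$. We call $\{\delta=\delta_0\}$ the {\it axis} of $\sigma$. The {\it regular part} of $M/\Gamma$ is the image of the points with trivial stabilizer.

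\begin{lem}\label{persist}
Assume that $\Gamma$ acts freely on the axis of $\sigma$. Let $X$ be a compact manifold containing the regular part of $M/\Gamma$ as an open set. Let $g_t$ be metrics on $X$ which converge to $g_0$ as $t\to0$, uniformly on compact subsets of the regular part. Then $(X,g_t)$ has a trap for small $t$.
\end{lem}

\begin{proof}
Choose $\delta_1>\delta_0$ so that $\Gamma$ acts freely on $\{\delta\leq\delta_1\}$, and let $W\subset X$ be the image of this compact set. Let $\mathcal U$ be the set of loops in $W$ whose lifts join a point to its image under $\sigma$.

A path from $y$ to $\sigma y$ passing through $x$ has $g_0$-length at least $\delta(x)$. In particular, a shortest path from a point $y$ of the axis to $\sigma y$ stays in the axis, and it gives a member of $\mathcal U$ of $g_0$-length $\delta_0$. The members of $\mathcal U$ which meet $\{\delta=\delta_1\}$ have $g_0$-length at least $\delta_1$.

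By the Arzel\`a--Ascoli theorem, the $g_t$-energy attains a positive minimum on $\mathcal U$. For small $t$, the minimizers lie in $\{\delta<\delta_1\}$, hence in the interior of $\mathcal U\subset\Lambda X$. So they are closed geodesics, they form a compact set, and this set is a trap.
\end{proof}

To compute fundamental groups we use Armstrong's theorem \cite{Ar}. Let $\widetilde\Gamma$ be the group of all lifts of elements of $\Gamma$ to the universal covering of $M$. If $\widetilde\Gamma$ is generated by elements with fixed points, then $M/\Gamma$ is simply connected. The resolutions below replace factors $\C^2/\pm1$ by $T^*\PP^1$, and they do not change the fundamental group.

\subsection{Holonomy $SU(n)$}
Let $n\geq3$. Let $Y$ be the double covering of $\PP^{n-2}$ branched along a smooth hypersurface of degree $2n-2$, and let $\iota$ be the covering involution. The holomorphic forms on $Y$ are spanned by $1$ and a volume form $\Omega_Y$ with $\iota^*\Omega_Y=-\Omega_Y$. Give $Y$ the Ricci-flat metric in the pull-back of the hyperplane class, which is $\iota$-invariant. Let $C=\C/\Z[\sqrt{-1}]$, and let $M=C\times C\times Y$ with the product metric $g_0$. Let $\Gamma\cong\Z_2^3$ be generated by
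\begin{align*}
s_1(z,w,y)&=(-z,\,-w,\,y),\\
s_2(z,w,y)&=(\tfrac12-z,\,\tfrac12-w,\,y),\\
s_3(z,w,y)&=(z,\,\tfrac{\sqrt{-1}}2-w,\,\iota y).
\end{align*}

\begin{prop}\label{su}
The blow-up $X$ of $M/\Gamma$ along its singular locus is a simply connected projective manifold. It has a Ricci-flat K\"ahler metric with holonomy $SU(n)$ which has a trap.
\end{prop}

\begin{proof}
Each $s_is_j$ with $i\neq j$ translates $w$ non-trivially, and
$$
\sigma:=s_1s_2s_3\colon(z,w,y)\mapsto(z+\tfrac12,\,\tfrac{1+\sqrt{-1}}2-w,\,\iota y)
$$
translates $z$. So $s_1,s_2,s_3$ are the only non-trivial elements with fixed points. Their fixed loci are smooth of codimension $2$, and on them $2w$ equals $0$, $\frac12$ and $\frac{\sqrt{-1}}2$, respectively. The axis of $\sigma$ is $\{2w=\frac{1+\sqrt{-1}}2,\ \iota y=y\}$. Hence these four sets are pairwise disjoint. In particular, $\Gamma$ acts freely on the axis, and $\mu\colon X\to M/\Gamma$ is a crepant resolution.

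Every translation in $\pi_1(C\times C)$ is a product of two lifts of $s_1$ with fixed points. If $n=3$, the same holds for $\pi_1(Y)$ and $s_3$. If $n\geq4$, then $\pi_1(Y)=1$. So $X$ is simply connected. The $\Gamma$-invariant holomorphic forms on $M$ are spanned by $1$ and $dz\wedge dw\wedge\Omega_Y$. Thus $K_X$ is trivial and $h^{p,0}(X)=0$ for $0<p<n$. By the decomposition theorem \cite{Be}, every Ricci-flat K\"ahler metric on $X$ has holonomy $SU(n)$.

The K\"ahler class of $g_0$ descends to a rational ample class $\kappa_0$ on $M/\Gamma$. Let $\kappa$ be an ample class on $X$. By Tosatti's theorem \cite[Th.\,1.1]{To}, the Ricci-flat metrics in the classes $\mu^*\kappa_0+t\kappa$ converge as $t\to0$, smoothly on compact subsets of the complement of the exceptional divisor. The limit is the singular Ricci-flat metric of $(M/\Gamma,\kappa_0)$, which by its uniqueness is $g_0$. Now Lemma \ref{persist} applies.
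\end{proof}

\begin{rem}
The action of $\sigma$ on $(z,w)$ induces a free anti-symplectic involution of the Kummer surface of $C\times C$. After a rotation of the complex structure, this is a real $K3$ surface without real points in the sense of \cite{Yo}.
\end{rem}

\subsection{Holonomy $G_2$ and $Spin(7)$}
We use the following results of Joyce \cite{J1}, \cite{J2}, \cite[Chaps.\,10, 11, 13]{J3}. Let a finite group $\Gamma$ preserve a flat $G_2$-structure on $T^7$ or a flat $Spin(7)$-structure on $T^8$. Write $D$ for a $4$-ball modulo $\pm1$. In the first case, assume that the singular set of the quotient is a disjoint union of flat tori with neighborhoods $T^3\times D$. In the second case, assume that it is a union of pieces with neighborhoods (i) $T^4\times D$ or (ii) $(T^4/\pm1)\times D$, which meet only at (iii) points with neighborhoods $D\times D$. Then the resolution $X$ by Eguchi--Hanson spaces has metrics $g_t$ with holonomy in $G_2$ or $Spin(7)$, which converge to the flat metric uniformly on compact subsets of the regular part.

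If $X$ is simply connected, the holonomy is exactly $G_2$ in the first case. In the second case it is exactly $Spin(7)$ provided that
\begin{equation}\label{ahat}
-1-b^2+b^3+b^4_+-2b^4_-=24 .
\end{equation}
Resolving a piece of type (i), (ii) or (iii) adds $(1,4,3,3)$, $(1,0,3,3)$ or $(0,0,1,0)$, respectively, to $(b^2,b^3,b^4_+,b^4_-)$.

Define commuting involutions of $T^8=\R^8/\Z^8$ by
\begin{align*}
s_1(x)&=(-x_1,\,-x_2,\,-x_3,\,-x_4,\,x_5,\,x_6,\,x_7,\,x_8),\\
s_2(x)&=(\tfrac12-x_1,\,-x_2,\,\tfrac12-x_3,\,-x_4,\,x_5,\,x_6,\,x_7,\,x_8),\\
s_3(x)&=(x_1,\,x_2,\,-x_3,\,\tfrac12-x_4,\,\tfrac12-x_5,\,-x_6,\,x_7,\,x_8),\\
s_4(x)&=(x_1,\,\tfrac12-x_2,\,x_3,\,-x_4,\,x_5,\,\tfrac12-x_6,\,x_7,\,-x_8),\\
s_5(x)&=(x_1,\,x_2,\,x_3,\,x_4,\,-x_5,\,-x_6,\,-x_7,\,-x_8).
\end{align*}
Let $\Gamma_8=\langle s_1,\dots,s_5\rangle$. The subgroup $\Gamma_7=\langle s_1,\dots,s_4\rangle$ acts on the torus $T^7$ obtained by omitting $x_7$. Set $z_k=x_{2k-1}+\sqrt{-1}x_{2k}$, and let $\omega_m$ be the standard K\"ahler form in $z_1,\dots,z_m$. Then $\Gamma_7$ preserves the $G_2$-form $\omega_3\wedge dx_8+{\rm Re}(dz_1dz_2dz_3)$, and $\Gamma_8$ preserves the $Spin(7)$-form $\frac12\omega_4^2+{\rm Re}(dz_1dz_2dz_3dz_4)$.

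\begin{prop}\label{exc}
The resolutions of $T^7/\Gamma_7$ and $T^8/\Gamma_8$ are simply connected. They have metrics with holonomy $G_2$ and $Spin(7)$, respectively, which have traps.
\end{prop}

\begin{proof}
The element $\prod s_i^{e_i}$, $e_i\in\Z_2$, has a fixed point if and only if it translates no coordinate. For $x_1,\dots,x_6$, this means that
$$
e_1e_2,\quad(e_1+e_2)e_4,\quad(e_1+e_3)e_2,\quad(e_1+e_2+e_4)e_3,\quad e_3e_5,\quad(e_3+e_5)e_4
$$
all vanish. The non-trivial solutions are $s_1,\dots,s_5$, $s_1s_5$ and $s_2s_5$. The stabilizers in $\Gamma_8$ of the components of the fixed loci of $s_1,\dots,s_5$ are, in this order,
$$
\langle s_1,s_5\rangle,\quad\langle s_2,s_5\rangle,\quad\langle s_3\rangle,\quad
\langle s_4,s_1s_2\rangle,\quad\langle s_5,s_1,s_1s_2\rangle .
$$
In the last two cases $s_1s_2$ is a translation along the component. So Joyce's hypotheses hold for both groups.

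Every coordinate of the torus is reflected by some generator. The unit translation in that coordinate is then a product of two lifts with fixed points. Hence both resolutions are simply connected.

For $T^8/\Gamma_8$, counting invariant forms gives $(b^2,b^3,b^4_+,b^4_-)=(0,0,7,7)$. There are $1+2$ pieces of type (i), $2+2+4$ pieces of type (ii), and $32+32$ points of type (iii). So the resolution has $(b^2,b^3,b^4_+,b^4_-)=(11,12,104,40)$, and \eqref{ahat} holds.

Finally, let $\sigma=s_1s_2s_3\in\Gamma_7$, so that
$$
\sigma(x)=(x_1+\tfrac12,\,x_2,\,\tfrac12-x_3,\,\tfrac12-x_4,\,\tfrac12-x_5,\,-x_6,\,x_7,\,x_8).
$$
On its axis, $2x_3=2x_4=2x_5=\frac12$. On the other hand, $2x_4=0$ at the fixed points of $s_1$, $s_2$ and $s_4$, while $2x_3=0$ at those of $s_3$ and $2x_5=0$ at those of $s_5$. The fixed points of $s_1s_5$ and $s_2s_5$ are fixed by $s_5$. Hence both groups act freely on the axis, and Lemma \ref{persist} applies.
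\end{proof}

Propositions \ref{su} and \ref{exc} prove the Main Theorem 1.1 (3).

\end{document}
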